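\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{C})}

\title{Null-homotopic simple loops on Heegaard surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Heegaard splitting with bounded combinatorics and sufficiently large height, we determine the simple loops on the splitting surface which are null-homotopic in the manifold. They are the images of the meridians under the group generated by the homotopically trivial homeomorphisms of the two handlebodies. This answers a question of Minsky for these splittings. The same group turns out to consist of all mapping classes realized by homotopies of the surface in the manifold. We apply this to maps between $3$--manifolds.
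\end{abstract}

\maketitle

\section{Introduction}

Let $M=V_1\cup_S V_2$ be a Heegaard splitting of genus $g\ge2$ of a closed orientable $3$--manifold, and let $\iota\colon S\to M$ be the inclusion. A \emph{simple loop} is an essential simple closed curve on $S$, usually taken up to isotopy. We write $\Delta_i$ for the set of simple loops which bound disks in $V_i$, the \emph{meridians}, and $Z$ for the set of simple loops which are null-homotopic in $M$. Our subject is the following problem.
\begin{center}
\emph{Describe the set $Z$ in terms of the two handlebodies.}
\end{center}
Ohtsuki, Riley and Sakuma \cite{ORS} found a way of producing null-homotopic loops on the bridge sphere of a $2$--bridge link. Each of the two tangles has twists and reflections which preserve all homotopy classes in the tangle complement, and those of the two sides may be applied alternately. The same idea makes sense for a closed manifold. Let $\Gamma_i$ be the group of mapping classes $\phi$ of $S$, possibly reversing orientation, such that $\iota\phi$ is homotopic to $\iota$ within $V_i$. Set
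\[
\Gamma=\langle\Gamma_1,\Gamma_2\rangle .
\]
Then $Z$ contains the $\Gamma$--orbit of $\Delta_1\cup\Delta_2$. Minsky \cite[Question 5.4]{Gordon} asked when the two sets are equal. To our knowledge, equality has not been established for any splitting of a closed hyperbolic manifold; the earlier results are reviewed in Section~\ref{sec:known}.

We prove equality for all long splittings of bounded geometry.

\begin{Theorem}\label{thm:loops}
For any $g\ge2$ and $K\ge1$ there is a number $L_0$ with the following property. If a Heegaard splitting of genus $g$ is $K$--bounded of length at least $L_0$, then
\[
Z=\Gamma\cdot(\Delta_1\cup\Delta_2).
\]
\end{Theorem}

Here ``$K$--bounded of length $L$'' means that $M$ is hyperbolic and consists of two handlebodies joined by a chain of $L$ product blocks, all pieces having geometry bounded in terms of $K$; see Definition~\ref{def:bounded}.

One might expect more null-homotopic loops to come from the group
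\[
\Gamma(M,S)=\{\phi \mid \iota\phi \text{ is homotopic to } \iota \text{ in } M\},
\]
which contains $\Gamma$. Koda and Sakuma \cite{KS} asked when the two groups coincide, and showed that they can differ.

\begin{Theorem}\label{thm:group}
Under the assumption of Theorem~\ref{thm:loops}, we have $\Gamma(M,S)=\Gamma$.
\end{Theorem}

The geometric assumption can be checked from the gluing map, by the work of Brock, Minsky, Namazi and Souto \cite{BMNS}. The terms in the next statement are explained in Section~\ref{sec:bounded}.

\begin{Corollary}\label{cor:examples}
The conclusions of Theorems~\ref{thm:loops} and \ref{thm:group} hold in the following cases.
\begin{enumerate}
\item The splitting has $R$--bounded combinatorics, and its height exceeds a constant depending only on $R$ and the marked handlebody used.
\item The gluing map is a sufficiently high power of a generic pseudo-Anosov map.
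\end{enumerate}
\end{Corollary}

Our constant $L_0$ depends on $K$. We do not prove the theorems for all splittings of large Hempel distance.

The proof turns the construction of \cite{ORS} around. A word in $\Gamma_1$ and $\Gamma_2$ gives a homotopy in which $S$ travels back and forth between the two handlebodies, like the level spheres under the fold maps of \cite{ORS}. Given $c\in Z$, we vary the conformal structure of $S$ until the harmonic map homotopic to $\iota$ makes $c$ very short. We show that the resulting homotopy is again of this back-and-forth kind, and we read off a word from its successive trips. While the surface has a short compression we do not control its location at all. The main point is that it reappears in the correct place, and in the correct homotopy class, when the compression ceases to be short.

The paper is arranged as follows. Section~\ref{sec:known} collects the background. In Section~\ref{sec:bounded} we introduce the splittings to be studied. In Section~\ref{sec:primitive} we estimate the elements of $\pi_1(V_i)$ which lie in proper free factors. The family of harmonic maps is constructed in Section~\ref{sec:family} and followed through $M$ in Section~\ref{sec:follow}, where both theorems are proved. Section~\ref{sec:maps} contains applications to maps between $3$--manifolds, and Section~\ref{sec:questions} lists some questions.

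\section{Simple loops on splitting surfaces}\label{sec:known}

In this section we recall what is known about the problem, and indicate the origin of our tools.

For a $2$--bridge sphere, the counterpart of $\Gamma$ is a reflection group of the Farey tessellation, introduced in \cite{ORS}. Lee and Sakuma \cite{LS} proved that the two orbits found there contain all null-homotopic simple loops. They used small cancellation theory for a one-relator presentation of the link group, which has no counterpart for a closed manifold.

For Heegaard splittings, the closest work is that of Ohshika and Sakuma \cite{OS}. With Bowditch, they showed that the orientation-preserving parts of $\Gamma_1$ and $\Gamma_2$ generate their free product when the Hempel distance is large. For splittings with bounded combinatorics and large height, they found a nonempty open set of projective laminations which contains no element of $Z$. Theorem~\ref{thm:loops} determines all of $Z$ under the same hypothesis.

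Koda and Sakuma \cite{KS} studied $\Gamma(M,S)$ by means of the degree of a homotopy of $S$. They used it to show that $\Gamma(M,S)$ can be larger than $\Gamma$ for splittings induced by open books.

Namazi and Souto \cite{NS} used the long product region in $M$ to study generating sets and splittings, when the gluing map is a high power of a generic pseudo-Anosov map. The idea of following a family of harmonic maps of bounded area through such a region is due to Hass, Thompson and Thurston \cite{HTT}. We combine it with Minsky's notion of primitive stability \cite{MinskyPS}. The argument in Lemma~\ref{lem:bounded-words} is modeled on his proof that $\mathrm{Out}(F)$ acts properly on the primitive stable characters of a free group $F$.

\section{Heegaard splittings of bounded geometry}\label{sec:bounded}

In this section we define the class of splittings, and deduce Corollary~\ref{cor:examples} from the two theorems. We begin with the easy inclusions.

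\begin{Lemma}\label{lem:easy}
We have $\Gamma\subset\Gamma(M,S)$. The set $Z$ is $\Gamma$--invariant, and contains $\Gamma\cdot(\Delta_1\cup\Delta_2)$.
\end{Lemma}

\begin{proof}
A homotopy in $V_i$ is a homotopy in $M$, so the group $\Gamma(M,S)$ contains $\Gamma_1$ and $\Gamma_2$. It preserves the homotopy class in $M$ of every loop.
\end{proof}

\begin{Example}\label{ex:reflection}
The Dehn twist about a meridian of $V_i$ belongs to $\Gamma_i$. If we write $V_i$ as the product of a planar surface and an interval, the reflection in the interval gives an orientation-reversing element of $\Gamma_i$. These correspond to the twists and reflections of \cite{ORS}.
\end{Example}

Fix Riemannian metrics on a handlebody $V$ and on a closed orientable surface $\Sigma$, both of genus $g$. Give $\Sigma\times[0,1]$ the product metric.

\begin{Definition}\label{def:bounded}
Let $L$ be a positive integer. Thicken $S$ to a product $S\times[0,L]$, and keep the names $V_1$ and $V_2$ for the complementary handlebodies. The splitting is \emph{$K$--bounded of length $L$} if this can be done so that the following hold.
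\begin{enumerate}
\item $M$ has a hyperbolic metric $\sigma$ of injectivity radius at least $1/K$.
\item Each $V_i$ is $K$--bilipschitz homeomorphic to $V$.
\item Each \emph{block} $S\times[j-1,j]$ is $K$--bilipschitz homeomorphic to $\Sigma\times[0,1]$.
\end{enumerate}
The pieces carry their path metrics. The homeomorphisms need not respect any marking.
\end{Definition}

Fix a complete marking on $\partial V$. If $M$ is obtained by gluing two copies of $V$, then $S$ inherits two markings $\mu_1$ and $\mu_2$. Their distance $d(\mu_1,\mu_2)$ in the curve complex is the \emph{height}. The splitting has \emph{$R$--bounded combinatorics} if the projections of $\mu_1$ and $\mu_2$ to every proper essential subsurface are at distance at most $R$, and
\[
d(\mu_1,\mu_2)\le d(\Delta_i,\mu_{3-i})+R\qquad(i=1,2).
\]

\begin{proof}[Proof of Corollary~\ref{cor:examples} from Theorems~\ref{thm:loops} and \ref{thm:group}]
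(1) By \cite[Theorem 8.1]{BMNS}, if the height is large in terms of $R$, then $M$ is hyperbolic and uniformly bilipschitz to a model. The model consists of the two handlebodies with fixed metrics, joined by the universal curve over a Teichm\"uller geodesic. At the ends of the geodesic, $\mu_1$ and $\mu_2$ respectively have bounded length. The geodesic stays in a thick part determined by $R$ \cite{Rafi}, and its length tends to infinity with the height. Cut it into segments of length between $1$ and $2$. This shows that the splitting is $K$--bounded, with $K$ independent of the height and with length tending to infinity.

(2) A pseudo-Anosov map $f$ is \emph{generic} for $(V_1,V_2)$ if its attracting lamination is not a limit of meridians of $V_1$ and its repelling lamination is not a limit of meridians of $V_2$. Consider the splitting with meridian sets $\Delta_1$ and $f^n(\Delta_2)$. The markings $\mu_1$ and $f^n(\mu_2)$ have uniformly bounded subsurface projections, and their distance tends to infinity. By genericity and the quasiconvexity of meridian sets \cite{MM}, the displayed inequalities hold with $R$ independent of $n$; compare \cite{AS}. Thus (1) applies.
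\end{proof}

\begin{Convention}
From now on the splitting is $K$--bounded of length $L$. A quantity is \emph{bounded} if it has an upper bound depending only on $g$ and $K$. We assume that $L$ is large in terms of $g$ and $K$, and shall increase the requirement finitely many times. Put
\[
W_1=M-V_2,\qquad W_2=M-V_1,\qquad P=W_1\cap W_2=S\times(0,L),
\]
and regard $\iota$ as the inclusion of a level surface of $P$. The inclusion $V_i\subset W_i$ is a homotopy equivalence. So $\phi\in\Gamma_i$ if and only if $\iota\phi\simeq\iota$ in $W_i$. A path from $V_1$ to $V_2$ crosses every block, whence
\begin{equation}\label{eq:far}
d(V_1,V_2)\ge L/K .
\end{equation}
\end{Convention}

\section{Free factors of the handlebody groups}\label{sec:primitive}

In this section we show that the elements of proper free factors of $\pi_1(V_i)$ are undistorted in $M$, and draw two consequences.

Fix a base point of $V$ and a free basis of $F=\pi_1(V)$. For a given $i$, use Definition~\ref{def:bounded}(2) to identify $F$ with $\pi_1(V_i,o)=\pi_1(W_i,o)$. Let
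\[
\rho\colon F\longrightarrow\pi_1(M,o)\subset\PSL
\]
be the natural epimorphism, normalized so that $o$ lifts to a fixed point $\tilde o\in\HH^3$. The basis elements move $\tilde o$ a bounded distance.

An element of $F$ is \emph{primitive} if it belongs to a free basis, and \emph{separable} if it belongs to a proper free factor. Primitive elements are separable because $g\ge2$. We write $\|a\|$ for the translation length of $a$ in the Cayley tree.

A representation of $F$ in $\PSL$ is \emph{primitive stable} if the orbit map of the Cayley tree sends the axes of primitive elements to quasigeodesics with uniform constants. We use two published results.
\begin{itemize}
\item A discrete faithful representation without parabolic elements is primitive stable (Jeon, Kim, Ohshika and Lecuire \cite[Theorem 1.1]{JKOL}).
\item Primitive stability is an open condition, and the quasigeodesic constants can be chosen locally uniformly (Minsky \cite[Lemma 3.2]{MinskyPS}).
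\end{itemize}

\begin{Proposition}\label{prop:separable}
There is a constant $C=C(g,K)$ such that the following holds when $L$ is large. For every separable $a\ne1$, the element $\rho(a)$ has translation length at least $\|a\|/C$, and its closed geodesic in $M$ lies within distance $C$ of $o$.
\end{Proposition}

\begin{proof}
We first claim that $\rho$ is primitive stable with bounded constants when $L$ is large. If not, there are splittings of $M_n$ with lengths tending to infinity for which no uniform constants exist along any subsequence. The representations $\rho_n$ lie in a compact set, so we may assume that they converge to $\rho_\infty$.

Let $w\in F$ be nontrivial. It is represented by a loop in $V_i$ whose length has a bound $\ell$ independent of $n$. If $\rho_n(w)=1$, then the lift of this loop contracts in the ball of radius $\ell$ about $\tilde o$. For large $n$ this ball projects into $W_i$, by \eqref{eq:far}, which contradicts $w\ne1$. Hence, for large $n$, the element $\rho_n(w)$ is nontrivial and has translation length at least $2/K$. The same bound holds for $\rho_\infty(w)$.

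Thus $\rho_\infty$ is faithful and discrete, and has no parabolic elements. By the two results above, the $\rho_n$ are eventually primitive stable with uniform constants. This contradiction proves the claim.

Now let $a\ne1$ lie in a proper free factor, and let $b$ be a basis element of a complementary factor. Each $a^nb$ is primitive. Its cyclically reduced form contains a power of the cyclically reduced form of $a$, with exponent tending to infinity with $n$. So every segment of the axis of $a$ lies on the axis of a primitive element. The axis of $a$ is therefore sent to a quasigeodesic with the same constants, and both assertions follow from the Morse lemma.
\end{proof}

\begin{Corollary}\label{cor:disjoint}
Let $\phi\in\Gamma$. If $c\in Z$ is disjoint from a loop in $\phi(\Delta_i)$, then $c\in\phi(\Delta_i)$.
\end{Corollary}

\begin{proof}
By Lemma~\ref{lem:easy} we may assume $\phi=1$. Then $c$ misses an essential disk of $V_i$, so it represents a separable element. By Proposition~\ref{prop:separable}, this element is trivial in $F$. Dehn's lemma gives $c\in\Delta_i$.
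\end{proof}

\begin{Lemma}\label{lem:bounded-words}
For every $r>0$ there is $r'=r'(g,K,r)$ with the following property. Suppose that $F=A_+*A_-$ with both factors nontrivial, and that $Y\subset A_+\cup A_-$ is a finite generating set of $F$. Suppose that each element of $\rho(Y)$ moves a point $p\in\HH^3$ at most $r$. Then there is $u\in F$ such that every element of $uYu^{-1}$ has word length at most $r'$, and
\[
d(\rho(u)p,\tilde o)\le r'.
\]
\end{Lemma}

\begin{proof}
We begin with an observation. Let $B$ be a finite set of nontrivial elements of $F$ such that $b$ and $bb'$ are separable for all distinct $b,b'\in B$. Assume that each element of $\rho(B)$ moves $p$ at most $s$. Then $\|b\|\le Cs$ and $\|bb'\|\le2Cs$ by Proposition~\ref{prop:separable}. If the axes of $b$ and $b'$ are at distance $d>0$, then $\|bb'\|=\|b\|+\|b'\|+2d$, so $d\le Cs$. The $\lceil Cs\rceil$--neighborhoods of the axes are thus pairwise intersecting subtrees, and have a common vertex. Consequently
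\begin{equation}\label{eq:helly}
\text{a conjugate of $B$ consists of words of length at most $3Cs+2$.}
\end{equation}

Discard the identity from $Y$, and put $Y_\pm=Y\cap A_\pm$. This set generates $A_\pm$, and \eqref{eq:helly} applies to it with $s=r$. Up to conjugation there are therefore only finitely many possibilities for $Y_\pm$. Choose a free basis of the subgroup generated by each possibility. We obtain a number $k=k(g,K,r)$ and a free basis $B_\pm$ of $A_\pm$ such that the elements of $B_\pm$ are words of length at most $k$ in $Y_\pm$, and conversely.

The union $B=B_+\cup B_-$ is a free basis of $F$. Its elements, and the products of two distinct ones, are primitive. So \eqref{eq:helly} applies to $B$ with $s=kr$. This gives $u$ such that the words in $uBu^{-1}$, and hence those in $uYu^{-1}$, have length bounded in terms of $g$, $K$ and $r$.

The elements of $\rho(uYu^{-1})$ now move both $\tilde o$ and $\rho(u)p$ by an amount bounded in the same terms. They generate $\pi_1(M)$, so two of them do not commute. If the segment from $\tilde o$ to $\rho(u)p$ were very long, both would act on its middle part almost as translations along it. Their commutator would then move the midpoint less than $2/K$, contrary to the bound on the injectivity radius. This bounds the length of the segment.
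\end{proof}

\section{Constructing a family of maps $S\to M$}\label{sec:family}

In this section we construct a path-connected family of maps of bounded area, in which any prescribed element of $Z$ becomes short.

Let $\tau$ be a Riemannian metric on $S$. Since $\iota_*$ is onto the nonelementary group $\pi_1(M)$, there is a unique harmonic map $h_\tau\colon(S,\tau)\to(M,\sigma)$ homotopic to $\iota$, and it minimizes energy in its homotopy class \cite{ES,Hartman}. It varies continuously in the $C^1$ topology along smooth paths of metrics \cite{EL}. Its area is at most $4\pi(g-1)$; see \cite{MinskyH,HTT}.

The form $h_\tau^*\sigma$ may be degenerate, so we use slightly larger metrics. Let $\XX$ be the set of pairs $\xi=(\tau,m)$ of Riemannian metrics on $S$ such that
\[
m-h_\tau^*\sigma\ \text{ is positive definite},\qquad \operatorname{area}(m)<4\pi g .
\]
When $\xi$ is given, we write $h=h_\tau$ and measure lengths on $S$ with $m$. The map $h$ does not increase lengths.

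Put $\eps=1/(10K)$. A simple loop of length less than $\eps$ is \emph{short}. We call $\xi$ \emph{thin} if it has a short loop, and \emph{thick} if the systole of $m$ exceeds $\eps/2$. Both conditions are open. Every $\xi$ satisfies at least one of them, since a shortest essential loop is simple.

\begin{Lemma}\label{lem:family}
Any two points of $\XX$ are joined by a path along which $m$ and $h$ vary continuously. For each $c\in Z$ there is $\xi\in\XX$ having a short loop isotopic to $c$.
\end{Lemma}

\begin{proof}
Given $(\tau_0,m_0)$ and $(\tau_1,m_1)$, join $\tau_0$ to $\tau_1$ linearly, and put $m'_t=h_{\tau_t}^*\sigma+\eta\tau_t$. For small $\eta>0$, all the pairs $(\tau_t,m'_t)$ belong to $\XX$, and $m'_j\le m_j$ for $j=0,1$. The linear paths from $m'_j$ to $m_j$ complete the required path.

Let $c\in Z$. Choose a smooth map $f\simeq\iota$ which is constant on an annular neighborhood of $c$. Let $\tau_n$ be metrics which agree outside the annulus, and for which the annulus contains an essential flat cylinder of modulus $n$. The energy $E$ of $f$ is independent of $n$, and the energy of $h_{\tau_n}$ is at most $E$. By the Cauchy--Schwarz inequality, some circle of the cylinder has image of length at most $\sqrt{2E/n}$. Take $n$ large, and then $m=h_{\tau_n}^*\sigma+\eta\tau_n$ with $\eta$ small.
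\end{proof}

By the systolic inequality \cite{Hebda}, there is $r_0=r_0(g)\ge1$ such that every metric on $S$ of area less than $4\pi g$ has an essential loop of length at most $r_0$.

\begin{Lemma}\label{lem:thick}
There is a bounded number $R$ with the following property. Let $\xi$ be thick, and let $x$ lie on an essential loop of length at most $r_0$. Then $\pi_1(S,x)$ is generated by loops of length at most $R$, and $h(S)$ has diameter at most $R$.
\end{Lemma}

\begin{proof}
Choose a smooth function $f$ on $S$ with $|f-d(x,\cdot)|\le1$ and $|\nabla f|\le2$. By the coarea formula, there is a bounded regular value $s>r_0+1$ whose level set has total length less than $\eps/2$. Since $\xi$ is thick, each circle of this level set bounds a disk in $S$. None of these disks contains $x$, because the essential loop through $x$ misses the level set.

Let $S_0$ be the closure of the complement of these disks. It is connected, it contains $x$, and $f\le s$ on it. Loops in $S_0$ generate $\pi_1(S,x)$. Subdivide such a loop into arcs of length at most $1$, and join the division points to $x$ by shortest paths. This expresses it as a product of loops of length at most $2s+3$.

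On each of the disks, lift $h$ to $\HH^3$. The boundary is mapped into a ball of radius $\eps$. The squared distance from the center is a convex function, so its composition with the lift is subharmonic. Hence the whole disk is mapped into that ball. This bounds the diameter of $h(S)$.
\end{proof}

\section{Following the family through $M$}\label{sec:follow}

In this section we prove Theorems~\ref{thm:loops} and \ref{thm:group}. For $\phi\in\Gamma$ and $i\in\{1,2\}$, we say that $\xi\in\XX$ \emph{has position $(i,\phi)$} if
\[
h(S)\subset W_i\quad\text{and}\quad h\simeq\iota\phi\ \text{ as maps into } W_i .
\]
We shall describe a thin point by its short loops, and a thick point by its position.

\subsection{Thin points}

\begin{Lemma}\label{lem:short}
Let $\xi\in\XX$ and $\phi\in\Gamma$. If one short loop belongs to $\phi(\Delta_i)$, then all short loops do.
\end{Lemma}

\begin{proof}
Let $\delta\in\phi(\Delta_i)$ and $\delta'$ be short loops. We may assume that they are transverse. The image of a short loop lies in an embedded ball of $M$, so $\delta'\in Z$. If the loops are disjoint, we apply Corollary~\ref{cor:disjoint}.

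If they meet, then $h(\delta\cup\delta')$ lies in an embedded ball of radius $\eps$. So every loop in a regular neighborhood $N$ of $\delta\cup\delta'$ is null-homotopic in $M$. If all components of $\partial N$ were inessential, then $N$ would carry $\pi_1(S)$, and $\pi_1(M)$ would be trivial. Hence some component $\beta$ of $\partial N$ belongs to $Z$. Apply Corollary~\ref{cor:disjoint} first to $\delta$ and $\beta$, and then to $\beta$ and $\delta'$.
\end{proof}

The next lemma recovers the position when the surface becomes thick again.

\begin{Lemma}\label{lem:transition}
Let $\xi$ be thick. Suppose that it has a short loop $\delta$ with $\phi(\delta)\in\Delta_i$, where $\phi\in\Gamma$. Then $\xi$ has position $(i,\phi)$.
\end{Lemma}

\begin{proof}
Choose $x\in\delta$. Let $\theta\colon\pi_1(S,x)\to F=\pi_1(W_i,o)$ be the epimorphism induced by $\iota\phi$; it is defined up to conjugation. Since $h\simeq\iota\phi$ in $M$, there is a $\rho\theta$--equivariant lift of $h$ to the universal covers. Let $p\in\HH^3$ be the image of the base point. If $y$ is a loop at $x$, then $\rho\theta(y)$ moves $p$ by at most the length of $y$.

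We first find generators adapted to $\delta$. Cut $S$ along $\delta$, and let $x_+$ and $x_-$ be the two copies of $x$. Take the generators given by Lemma~\ref{lem:thick}, make them transverse to $\delta$, and cut them at $\delta$. Each becomes a product of powers of $\delta$ and of paths in the cut surface which have endpoints in $\{x_+,x_-\}$ and length at most $R+1$.

If $\delta$ separates $S$, these paths are loops. The disk bounded by $\phi(\delta)$ gives a decomposition $F=A_+*A_-$ with nontrivial factors, and $\theta$ sends the loops at $x_\pm$ into $A_\pm$.

If $\delta$ does not separate, then one of the paths, say $t$, can be taken to run from $x_+$ to $x_-$. Composing with $t^{\pm1}$, we turn the other paths into loops at $x_+$. The disk gives a decomposition $F=A_+*A_-$ in which $A_-=\langle\theta(t)\rangle$ and $A_+$ contains the images of the loops at $x_+$.

In both cases, after adding $\delta$, we have a finite generating set $X$ of $\pi_1(S,x)$ which consists of loops of length at most $3R+3$ and satisfies $\theta(X)\subset A_+\cup A_-$.

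Apply Lemma~\ref{lem:bounded-words} to $Y=\theta(X)$. Conjugating $\theta$ by $u$ replaces $p$ by $\rho(u)p$. So we may assume that the words in $\theta(X)$ have bounded length and that $d(p,\tilde o)$ is bounded. By Lemma~\ref{lem:thick}, $h(S)$ then lies within bounded distance of $o$. For large $L$, it is contained in $W_i$ by \eqref{eq:far}.

Let $\gamma$ be the projection to $M$ of the segment from $\tilde o$ to $p$. For $y\in X$, compare the loop $\gamma\,h(y)\,\gamma^{-1}$ with a loop of bounded length in $V_i$ representing $\theta(y)$. Both lift to paths of bounded length from $\tilde o$ to $\rho\theta(y)\tilde o$. The lifts are homotopic in a ball of bounded radius about $\tilde o$, and for large $L$ this ball projects into $W_i$. Hence $h\colon S\to W_i$ induces $\theta$. As $W_i$ is aspherical, $h\simeq\iota\phi$ in $W_i$.
\end{proof}

\subsection{Crossing the product region}

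\begin{Lemma}\label{lem:switch}
There is a bounded number $D\ge1$ with the following property. Suppose that $\xi$ is thick, has position $(j,\phi)$, and satisfies $d(h(S),V_j)>D$. Then $\xi$ has position $(3-j,\psi)$ for some $\psi\in\Gamma_j\phi$.
\end{Lemma}

\begin{proof}
The image $h(S)$ misses both handlebodies, so it lies in $P$. Thus $h\simeq\iota\psi$ in $P$ for some map $\psi\colon S\to S$, and $\iota\psi\simeq\iota\phi$ in $W_j$. In particular, the subgroup $Q=h_*\pi_1(S)$ of $\pi_1(P)\cong\pi_1(S)$ maps onto $F=\pi_1(W_j)$.

Suppose that $Q$ has infinite index. Then it is free, and $H^1(Q;\mathbb{R})$ pulls back injectively to an isotropic subspace of $H^1(S;\mathbb{R})$. So its rank is at most $g$. Since free groups of finite rank are Hopfian, the epimorphism $Q\to F$ is an isomorphism.

By Lemma~\ref{lem:thick}, $Q$ is generated by loops in $P$ of length at most $R$, based at a point $h(x)$. They lie in a bounded number of consecutive blocks. Each block deformation retracts onto either of its boundary components, with bounded Lipschitz constant and tracks of bounded length. So we can push all the loops into one boundary surface of a block, where they have bounded length, while moving the base point a bounded distance.

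This surface is uniformly bilipschitz to $\Sigma$, and only finitely many subgroups of $\pi_1(\Sigma)$ are generated by loops of length below a given bound. Choosing a basis for each free subgroup among them, we see that some basis element $a$ of $Q$ is represented by a loop of bounded length, at bounded distance from $h(x)$.

The image of $a$ in $F$ is primitive. By Proposition~\ref{prop:separable}, it is represented by a closed geodesic within distance $C$ of $V_j$. This geodesic has length at least $2/K$, so a loop of bounded length homotopic to it lies at bounded distance from it. Hence $d(h(x),V_j)$ is bounded. We choose $D$ larger than this bound, and conclude that $Q$ has finite index.

A proper subgroup of finite index in $\pi_1(S)$ has first Betti number greater than $2g$, and cannot be a quotient of $\pi_1(S)$. So $\psi_*$ is onto. Surface groups are Hopfian, and by the Dehn--Nielsen theorem we may take $\psi$ to be a homeomorphism. Since $\iota\psi\simeq\iota\phi$ in $W_j$, we have $\psi\phi^{-1}\in\Gamma_j$. Finally, $h\simeq\iota\psi$ in $P\subset W_{3-j}$.
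\end{proof}

We now also require $L/K>2D+R$. By \eqref{eq:far} and Lemma~\ref{lem:thick}, each thick $\xi$ then satisfies
\[
d(h(S),V_{3-i})>D
\]
for at least one $i$. We call such an $i$ a \emph{side} of $\xi$.

\subsection{Proofs of the theorems}

Call $\xi\in\XX$ \emph{standard} if at least one of the following holds.
\begin{itemize}
\item[(a)] Some short loop belongs to $\Gamma\cdot(\Delta_1\cup\Delta_2)$.
\item[(b)] $\xi$ is thick and has a position.
\end{itemize}

\begin{Lemma}\label{lem:standard}
Let $\xi$ be standard.
\begin{enumerate}
\item If $\xi$ is thick and $i$ is a side of $\xi$, then $\xi$ has position $(i,\phi)$ for some $\phi\in\Gamma$.
\item Every short loop belongs to $\Gamma\cdot(\Delta_1\cup\Delta_2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The point $\xi$ has some position $(j,\phi)$, by Lemma~\ref{lem:transition} in case (a) and by definition in case (b). If $j\ne i$, apply Lemma~\ref{lem:switch}.

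(2) In case (a) this is Lemma~\ref{lem:short}. In case (b), choose a side $i$ and a position $(i,\phi)$. The image of a short loop $\delta$ lies in an embedded ball of radius $\eps$, which is contained in $W_i$ because $D\ge1$. Thus $\phi(\delta)$ is null-homotopic in $W_i$, and belongs to $\Delta_i$ by Dehn's lemma.
\end{proof}

\begin{Proposition}\label{prop:all}
Every point of $\XX$ is standard.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:family}, some point has a short loop in $\Delta_1$, and so is standard. It therefore suffices to show that, along a path $\xi_t$ as in that lemma, the set of standard times is open and closed.

It is open. Indeed, a short loop remains short, and a map into the open set $W_i$ is homotopic in $W_i$ to all nearby maps.

Let standard times $t_n$ converge to $t$. Suppose first that $\xi_t$ has a short loop. This loop is short for $\xi_{t_n}$ when $n$ is large, so $\xi_t$ satisfies (a) by Lemma~\ref{lem:standard}(2).

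Otherwise $\xi_t$ is thick, and so is $\xi_{t_n}$ for large $n$. Take $n$ so large that the two harmonic maps are at distance less than $\eps$. Let $i$ be a side of $\xi_{t_n}$, and let $(i,\phi)$ be a position given by Lemma~\ref{lem:standard}(1). The geodesic homotopy between the two maps misses $V_{3-i}$. Hence $\xi_t$ has position $(i,\phi)$, and satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Let $c\in Z$. By Lemma~\ref{lem:family}, it is isotopic to a short loop of some $\xi\in\XX$. Proposition~\ref{prop:all} and Lemma~\ref{lem:standard}(2) give $c\in\Gamma\cdot(\Delta_1\cup\Delta_2)$. The other inclusion is Lemma~\ref{lem:easy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We first note that $\XX$ has a thick point. Since $\pi_1(M)$ is not free, there is a loop $c\in\Delta_2-\Delta_1$. Join a point having a short loop in $\Delta_1$ to a point at which $c$ is short. If every point of the path were thin, then by Lemma~\ref{lem:short} the condition that the short loops belong to $\Delta_1$ would be open and closed along it. This would give $c\in\Delta_1$.

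Let $\xi=(\tau,m)$ be thick, with side $i$, and let $\psi$ be a diffeomorphism representing an element of $\Gamma(M,S)$. The map $h\psi$ is harmonic for $\psi^*\tau$ and homotopic to $\iota$. So $(\psi^*\tau,\psi^*m)$ is a thick point of $\XX$ with harmonic map $h\psi$. The two maps have the same image, so $i$ is a side of this point too.

By Proposition~\ref{prop:all} and Lemma~\ref{lem:standard}(1), there are $\phi,\phi'\in\Gamma$ with $h\simeq\iota\phi$ and $h\psi\simeq\iota\phi'$ in $W_i$. Hence $\iota\phi\psi\simeq\iota\phi'$ in $W_i$. This means that $\phi\psi\phi'^{-1}\in\Gamma_i$, and so $\psi\in\Gamma$.
\end{proof}

\section{Application to maps between $3$--manifolds}\label{sec:maps}

In this section we give two applications of Theorem~\ref{thm:group}. For a mapping class $\phi$, let $V_i\cup_\phi V_j$ be the manifold obtained from disjoint copies of $V_i$ and $V_j$ by identifying $x\in\partial V_i$ with $\phi(x)\in\partial V_j$. If $\phi\in\Gamma$, then the inclusions of the handlebodies and a homotopy from $\iota$ to $\iota\phi$ fit together to give a $\pi_1$--surjective map
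\begin{equation}\label{eq:map}
V_i\cup_\phi V_j\longrightarrow M .
\end{equation}
These maps are the analogues for closed manifolds of the maps constructed in \cite{ORS}. For high powers of a generic pseudo-Anosov map, their sources are the only ones of genus $g$.

\begin{Corollary}\label{cor:epi}
Let $M$ be as in Corollary~\ref{cor:examples}(2). A closed orientable $3$--manifold $M'$ with a Heegaard splitting of genus $g$ admits an epimorphism $\pi_1(M')\to\pi_1(M)$ if and only if its splitting is homeomorphic to $V_i\cup_\phi V_j$ for some $i,j\in\{1,2\}$ and $\phi\in\Gamma$.
\end{Corollary}

\begin{proof}
One direction is \eqref{eq:map}. Conversely, let $M'=H\cup H'$, and realize the epimorphism by a map $f\colon M'\to M$. Namazi and Souto \cite{NS} proved that, for a sufficiently high power, every generating $g$--tuple of $\pi_1(M)$ is Nielsen equivalent to the image of a basis of $\pi_1(V_1)$ or of $\pi_1(V_2)$. Every automorphism of the fundamental group of a handlebody is induced by a homeomorphism. Hence $f|_H$ and $f|_{H'}$ are homotopic to homeomorphisms $k\colon H\to V_i$ and $k'\colon H'\to V_j$, followed by the inclusions. The gluing map $\phi=k'k^{-1}|_S$ satisfies $\iota\phi\simeq\iota$ in $M$. By Theorem~\ref{thm:group}, it belongs to $\Gamma$.
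\end{proof}

The second application concerns domination by surface bundles, which is one of the themes of \cite{KS}. The degree computation below follows that paper.

\begin{Corollary}\label{cor:bundle}
Let the splitting be as in Theorem~\ref{thm:loops}. Let $E$ be an orientable $S$--bundle over the circle, and let $f\colon E\to M$ restrict to $\iota$ on a fiber. Then the degree of $f$ is even.
\end{Corollary}

\begin{proof}
The map $f$ is a homotopy from $\iota$ to $\iota\phi$, where $\phi$ is the monodromy. By Theorem~\ref{thm:group}, $\phi$ is a product of elements of $\Gamma_1\cup\Gamma_2$. This gives a second homotopy from $\iota$ to $\iota\phi$, which is a concatenation of homotopies each lying in $W_1$ or $W_2$. The two are homotopic relative to their ends, because $M$ is aspherical and $\iota_*\pi_1(S)=\pi_1(M)$ has trivial center. Each piece of the concatenation is a $3$--cycle modulo $2$ in some $W_i$, and $H_3(W_i;\mathbb{Z}/2)=0$.
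\end{proof}

\begin{Remark}\label{rem:orientation}
The reflections cannot be omitted from Theorem~\ref{thm:loops}. Let $\Gamma'$ be generated by the orientation-preserving elements of $\Gamma_1$ and of $\Gamma_2$, and let $\kappa\in\Gamma_1$ be a reflection as in Example~\ref{ex:reflection}. If $\delta$ belongs to a complete meridian system of $V_2$, then $\kappa(\delta)$ lies in $Z$ but not in $\Gamma'\cdot(\Delta_1\cup\Delta_2)$.

Indeed, suppose that $\kappa(\delta)\in\phi(\Delta_j)$ with $\phi\in\Gamma'$. By Corollary~\ref{cor:disjoint}, $\psi=\phi^{-1}\kappa$ sends the whole system into $\Delta_j$. So $V_2\cup_\psi V_j$ has free fundamental group, and its map \eqref{eq:map} to the aspherical manifold $M$ has degree zero.

Now compute the degree at an interior point of $V_1$. An orientation-preserving element of $\Gamma_i$ contributes an integral $3$--cycle in $W_i$, hence nothing. The homotopy for $\kappa$ is a chain in $W_1$ with boundary $\pm2[S]$, and contributes $\pm2$. The two handlebodies contribute $0$ or $\pm1$ in total. The degree is therefore nonzero, a contradiction.
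\end{Remark}

\section{Some questions}\label{sec:questions}

We close with two questions which our argument leaves open.

\begin{Question}
Do Theorems~\ref{thm:loops} and \ref{thm:group} hold whenever the Hempel distance exceeds a constant depending only on the genus? Do they hold for random Heegaard splittings?
\end{Question}

Bounded geometry was used for the compactness argument in Proposition~\ref{prop:separable}, for the lower bound on the injectivity radius, and for the finiteness argument in Lemma~\ref{lem:switch}. The first of these seems the hardest to replace.

\begin{Question}
Is there an analogue of Theorem~\ref{thm:loops} for bridge spheres with at least three bridges?
\end{Question}

In that setting the meridians of a hyperbolic link are parabolic, and one would need a version of Proposition~\ref{prop:separable} relative to them.

\end{document}
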